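\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\mK}{\mathcal K}
\newcommand{\mE}{\mathcal E}
\newcommand{\mT}{\mathcal T}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\hi}{\mathrm{high}}

\title{Sharp singularity bounds for random regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
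Let $d_0\le d\le n/2$, where $d_0$ is an absolute constant. We show that the adjacency matrix of a uniform random $d$-regular digraph on $n$ vertices is singular with probability $n^2\binom nd^{-1}$, up to a factor $d^{O(1)}$. For $d\le n^{c}$ we obtain the asymptotic formula $(1+o(1))(1-1/d)^dn^2\binom nd^{-1}$, which is the probability of two equal rows or columns. The proof counts null vectors modulo a prime power within a polynomial factor of $\binom nd$, and reduces this count to the study of linear relations among a small proportion of the rows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\mathcal M_{n,d}$ for the set of $n\times n$ matrices with entries $0$ and $1$ that have exactly $d$ ones in each row and each column. These are the adjacency matrices of $d$-regular digraphs on $[n]$, with loops permitted. Throughout, $M$ is uniform on $\mathcal M_{n,d}$ and
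\[
N:=\binom nd .
\]
Let $\mT$ be the event that $M$ has two equal rows or two equal columns. This event forces $\det M=0$, and its probability is of order $n^2/N$. We estimate the probability that $M$ is singular for any other reason.

\subsection{Background}

For matrices of independent uniform signs, Koml\'os \cite{Kom} proved that the singularity probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} that it is exponentially small. Tikhomirov \cite{Tik} found the correct exponential rate. Recently Hu, Song and Wu \cite{HSW} showed that parallel rows and columns account for it asymptotically.

For regular digraphs neither the rows nor the columns are independent. The first result is due to Cook.

\begin{theorem}[Cook \cite{Cook}]\label{thm:cook}
If $\min(d,n-d)\ge C\log^2n$, then $\pr(\det M=0)=O(d^{-1/18})$.
\end{theorem}

Cook conjectured a bound $Cn^{-c}$ for all $3\le d\le n-3$, and a bound $Ce^{-cn}$ when $\min(d,n-d)$ is proportional to $n$. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} obtained $O(d^{-1/2}\log^3d)$ for $C\le d\le cn/\log^2n$. For fixed $d\ge3$, Huang \cite{Huang} proved a bound $n^{-c}$ by counting null vectors over a finite field; see also M\'esz\'aros \cite{Mes}. Nguyen and Pan \cite{NP} improved the bound to $n^{-1/3+o(1)}$, and predicted that equal rows and columns give the leading term. Jain, Sah and Sawhney \cite{JSS} proved Cook's second conjecture, with an unspecified constant in the exponent, and Liang, Yu and Yu \cite{LYY} studied large corank in the same dense range. For $d\to\infty$ with $d=o(n)$, we know of no earlier bound smaller than every power of $n$.

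For \emph{undirected} regular graphs of fixed degree, Lei \cite{Lei} has just obtained a full asymptotic expansion of the singularity probability. An exponential bound for dense undirected regular graphs is proved in \cite{SWYY}.

\subsection{Main results and conjectures}

For $0<d<n$, the matrices $M$ and $\one\one^{\mathsf T}-M$ are singular together, so we assume $d\le n/2$.

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $d_0,C_1,c_0>0$ such that, whenever $d_0\le d\le n/2$,
\begin{equation}\label{eq:main}
\pr\big(\{\det M=0\}\setminus\mT\big)\le d^{C_1}n^{2-c_0}\binom nd^{-1}.
\end{equation}
\end{theorem}

We compute $\pr(\mT)$ in Lemma \ref{lem:twins}. Together with the theorem, this gives the following.

\begin{corollary}\label{cor:main}
For all $d_0\le d\le n/2$,
\begin{equation}\label{eq:order}
\frac14\,n^2\binom nd^{-1}\le\pr(\det M=0)\le 2d^{C_1}n^2\binom nd^{-1}.
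\end{equation}
With $c=c_0/(2C_1)$, we have uniformly for $d_0\le d\le n^{c}$, as $n\to\infty$,
\begin{equation}\label{eq:asym}
\pr(\det M=0)=(1+o(1))\Big(1-\frac1d\Big)^dn^2\binom nd^{-1}.
\end{equation}
\end{corollary}

In particular $\pr(\det M=0)=\binom nd^{-1+o(1)}$ whenever $\min(d,n-d)\to\infty$, at any speed. This determines the exponential rate on the whole range of Theorem \ref{thm:cook}.

\begin{remark}
For $d_0$ large, the right side of \eqref{eq:order} is at most $1/n$. The finitely many degrees $3\le d<d_0$ are covered by \cite{Huang}. Hence Cook's conjectured bound $Cn^{-c}$ holds for all $3\le d\le n-3$.
\end{remark}

We expect the asymptotic formula to need no restriction on the growth of $d$.

\begin{conjecture}\label{conj}
Formula \eqref{eq:asym} holds uniformly for $3\le d<n/2$.
\end{conjecture}

At $d=n/2$, complementary rows and columns add a term of the same order. We fall short of Conjecture \ref{conj} in two ways. Our proof does not treat $d<d_0$, and for $d>n^c$ it leaves the polynomial gap in \eqref{eq:order}. Section \ref{sec:obstacles} explains where these losses arise.

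\subsection{The general strategy}

A singular integer matrix has at least $q/2$ primitive null vectors modulo any prime power $q$. If the expected number of such vectors is bounded, the singularity probability is $O(1/q)$. This is the principle of Huang's proof \cite{Huang}, in which $q$ is a prime of size at most $n^{1/4}$. We need $q$ somewhat larger than $N/n^2$.

We reach this modulus through the powers of one prime $p$, and stop at the first power at which a vector is unusually likely to be a null vector. This is a $p$-adic form of the threshold scale in Tikhomirov's inversion of randomness \cite{Tik}. We count the exceptional vectors by moments, in the spirit of \cite{FJLS,HSW}. Growing powers of one prime are also used in \cite{Lei}, within a different argument. To obtain independence, we cut $M$ into a bounded number of blocks of rows and condition on the column sums of each block. The resulting moments count relations among a small proportion of the rows, and these can be estimated directly.

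\subsection{Organization of the paper}

Section \ref{sec:ideas} reduces Theorem \ref{thm:main} to two propositions and motivates their proofs. Section \ref{sec:prelim} collects comparison, discrepancy and anti-concentration estimates. Section \ref{sec:unstruct} treats unstructured null vectors, assuming one estimate on relations among few rows. Section \ref{sec:struct} proves that estimate and applies it to structured null vectors.

\subsection{Notation}

We put $\alpha=d/n$, $\Lambda=\alpha^{-d}(1-\alpha)^{d-n}$ and $\ee(x)=\exp(2\pi ix)$, and write $\|x\|$ for the distance from $x$ to $\Z$. The all-ones vector is $\one$, and $\E[Y;\mE]$ means $\E[Y1_{\mE}]$. For a matrix $X$, we write $X_S$ for the submatrix with row set $S$, $\sigma(X)$ for the vector of column sums, and $e_X(S,T)$ for the number of ones in $S\times T$. Rows are called \emph{free} if they are independent and uniform among the $N$ vectors in $\{0,1\}^n$ with $d$ ones.

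The letters $C,c$ and all implied constants are independent of $n$, $d$ and $d_0$. The constant $d_0$ is chosen last, so we may always assume that $d$, and hence $n$, is large. We often use
\begin{equation}\label{eq:basic}
2^d\le\alpha^{-d}\le N\le\Lambda\le dN,\qquad N\ge n^{C}\quad\text{for any fixed }C.
\end{equation}
The bound $\Lambda\le dN$ shows that replacing a free row by a row of independent Bernoulli$(\alpha)$ entries costs a factor of at most $d$ in any probability.

\section{Ideas of the proof}\label{sec:ideas}

\subsection{Structured and unstructured null vectors}

The constants $\eps,c_0,C_0$ are fixed in Section \ref{sec:disc}. Choose a prime $p\nmid d$ in $[d^{1/100},2d^{1/100}]$. One exists because at most $100$ primes in this interval divide $d$. Put
\[
q_0=p^{10},\qquad\lambda=d^{C_0}n^{2-c_0},
\]
and let $q=p^J$ be the largest power of $p$ not exceeding $N/\lambda$. Then $N^{1/2}\le q\le2^n$.

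Call a vector $v$ of length $n$ \emph{structured} if its reduction modulo $p$ agrees with a constant vector outside at most $\eps n$ coordinates. This is a modular version of the level-set condition in \cite{Cook}.

\begin{proposition}[Structured null vectors]\label{prop:struct}
The probability that $M$ has distinct columns and a structured primitive integer null vector is at most $2/q$.
\end{proposition}

\begin{proposition}[Unstructured null vectors]\label{prop:unstruct}
The probability that $M$ has distinct rows and an unstructured integer null vector is $O(q_0/q)$.
\end{proposition}

Every singular $M$ has a primitive integer null vector, and $q_0/q\le p^{11}\lambda/N$. So the two propositions give Theorem \ref{thm:main} with $C_1=C_0+1$. The rest of this section is motivation only.

\subsection{A model with independent rows}

Suppose that all $n$ rows were free. For a free row $R$, put $g_j(v)=p^j\pr(R\cdot v\equiv0\bmod p^j)$. The expected number of null vectors modulo $p^j$ is the average of $g_j(v)^n$ over $v$. By orthogonality of characters, the average of $(g_j(v)-1)^m$ is the expected number of relations among $m$ rows in which no coefficient vanishes.

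When $m$ is a small multiple of $n$, one hopes that this number is $d^{-cn}$. Vectors with $g_j(v)$ far from $1$ would then be negligible even with the weight $g_j(v)^n$, provided that $g_j(v)$ is at most a small power of $d$. Since $g_{j+1}\le pg_j$, this proviso holds at the first $j$ for which $g_j(v)>2$.

\subsection{Dealing with regularity and sparsity}\label{sec:obstacles}

Conditioning free rows on regularity costs about $d^{n/2}$, which exceeds the gain $d^{-cn}$. We therefore replace a row by a block of about $n/b$ rows with prescribed column sums. Centering is replaced by removing the Fourier frequencies that are nearly constant on the block.

For sparse rows the hoped-for moment bound is false, because of rare configurations in which many rows crowd into few columns. We exclude these by a discrepancy condition. Under that condition, the relations that matter come from rows that are equal, or equal modulo a space of low dimension.

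Two conditionally independent copies of a block may share many rows. Making this contribution smaller than $d^{-n/2}$ is what requires the factor $d^{C_0}$ in $\lambda$. The hypothesis $d\ge d_0$ lets a gain $d^{-cn}$ absorb losses $e^{O(n)}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Comparison with free rows}

Let $\pi_m(\sigma)$ be the probability that $m$ free rows have column sums $\sigma$, and let $\pi_m^*=\max_\sigma\pi_m(\sigma)$. We use the following special case of known enumeration formulas. It is contained in \cite[Theorem 1.2]{LW} for $d\le n^{1/5}$ (see also \cite{GMW}), in \cite[Theorem 1.1]{LW} for $n^{1/5}\le d<\mu_0n$ with a small constant $\mu_0$, and in \cite{CGM} for $d\ge\mu_0n$.

\begin{theorem}\label{thm:enum}
Fix $\theta>0$. Let $\theta n\le m\le n$ and $3\le d\le n/2$, and let $\sigma$ be a vector of nonnegative integers with sum $md$, any two of which differ by at most $2$. Uniformly as $n\to\infty$,
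\[
\pi_m(\sigma)=\binom{mn}{md}^{-1}\prod_{j=1}^n\binom m{\sigma_j}\cdot
\exp\Big(-\frac12+\frac{\sum_j(\sigma_j-m\alpha)^2}{2mn\alpha(1-\alpha)}+o(1)\Big).
\]
\end{theorem}

\begin{lemma}\label{lem:compare}
For fixed $\theta>0$ and $\theta n\le m\le n$, we have $\pi_m^*=e^{O(n)}d^{-n/2}$. If $|S|=s\le n/2$, then for every $x$,
\begin{equation}\label{eq:compare}
\pr(M_S=x)\le(C/N)^s.
\end{equation}
There is a constant $K$ such that, for each such $S$,
\begin{equation}\label{eq:typical}
\pr\big(\pi_s(\sigma(M_S))<K^{-n}d^{-n/2}\big)\le8^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Condition on all but two columns. By unimodality of binomial coefficients, moving their sums closer together cannot decrease $\pi_m$. So the maximum is attained at a balanced $\sigma$, whose entries differ by at most one. By Theorem \ref{thm:enum}, $\pi_m^*$ is within a constant factor of $\sqrt{nd}\,F_m$, where $F_m=\prod_j\pr(\mathrm{Bin}(m,\alpha)=\sigma_j)$. This proves the first claim.

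A balanced vector for $m+1$ is obtained by increasing the $d$ smallest entries of $\sigma$. In $F_{m+1}/F_m$, each of these contributes $(m+1)\alpha/(\sigma_j+1)=1+O(1/d)$. Each other entry contributes $(m+1)(1-\alpha)/(m+1-\sigma_j)=1+O(1/n)$. Thus $\pi^*_{n-s}\le C^s\pi_n^*$, and \eqref{eq:compare} follows from $\pr(M_S=x)\le N^{-s}\pi^*_{n-s}/\pi^*_n$.

Finally let $w(\sigma)=\exp(d^{-1/2}\sum_j|\sigma_j-s\alpha|)$. Sum over the $2^n$ choices of signs, and apply Hoeffding's exponential moment bound for sampling without replacement \cite{Hoe} to each row. This gives $\sum_\sigma\pi_s(\sigma)w(\sigma)\le2^ne^{s/2}$. Also $\sum_\sigma w(\sigma)^{-1}\le(C\sqrt d)^n$. By Cauchy--Schwarz, $\sum_\sigma\pi_s(\sigma)^{1/2}\le C^nd^{n/4}$. By \eqref{eq:compare}, the probability in \eqref{eq:typical} is therefore at most $C^nK^{-n/2}$.
\end{proof}

\subsection{Equal rows and columns}

\begin{lemma}\label{lem:twins}
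Uniformly for $d_0\le d\le n/2$, as $n\to\infty$, we have $\pr(\mT)\sim(1-1/d)^dn^2/N$.
\end{lemma}

\begin{proof}
Let $\sigma$ have $d$ entries equal to $d-2$ and the rest equal to $d$. Rows $1$ and $2$ agree with probability $\pi_{n-2}(\sigma)/(N\pi_n^*)$. By Theorem \ref{thm:enum} and Stirling's formula, this is asymptotic to
\[
\frac{\Lambda^2}N\Big(\frac{d(d-1)}{n(n-1)}\Big)^d\Big(\frac{(n-d)(n-d-1)}{n(n-1)}\Big)^{n-d}\sim\frac{(1-1/d)^d}N.
\]
There are $n(n-1)$ pairs of rows or of columns. By Bonferroni's inequality, it suffices to show that any two given coincidences have joint probability $O(n^{-3}/N)$. For two pairs of rows, or two pairs of columns, \eqref{eq:compare} gives $O(N^{-2})$.

Suppose now that rows $1,2$ agree and columns $1,2$ agree. At least $d-2$ further rows then meet both columns. So the probability is at most $C^dN^{-1}\binom n{d-2}\alpha^{2(d-2)}$, which suffices for $d\le\sqrt n$.

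For $d>\sqrt n$ we use the shuffling of \cite{Cook}. By averaging, some column $j\ge3$ shares at most $d/2$ ones with column $2$. Fix $j$, and condition on rows $1,2$ and on all columns other than $2,j$. The remaining rows with exactly one $1$ in columns $2,j$ are split uniformly into two parts of prescribed sizes, each at least $d/2-2$. At most one split makes columns $1,2$ equal. Hence the joint probability is $O(n2^{-d/2}/N)$.
\end{proof}

\subsection{Discrepancy properties}\label{sec:disc}

Call a $0/1$ matrix $X$ with $n$ columns \emph{$(\gamma,L)$-thin} if its column sums are at most $Ld$ and
\[
e_X(S,T)\le|S|+\gamma d|T|\qquad\text{for all $S$ and all $T$ with }|T|\ge L.
\]
This property is preserved when rows are deleted.

\begin{lemma}\label{lem:thin}
For each fixed $\gamma\in(0,1)$ there are $\eps_*(\gamma)>0$ and $L_*(\gamma)\ge2$ such that, with probability at least $1-N^{-2}$, every $M_S$ with $|S|\le\eps_*n$ is $(\gamma,L_*)$-thin.
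\end{lemma}

\begin{proof}
Consider a violating pair with $|S|=s$ and $|T|=t$. After discarding rows that miss $T$, we have $s\le dt$. Put $a=\lceil s+\gamma dt\rceil$, so that $a\ge(1+\gamma/2)s+\gamma dt/2$. By \eqref{eq:compare}, a violating pair of these sizes exists with probability at most
\[
C^s\binom ns\binom ntx^a,\qquad x:=\frac{est\alpha}a\le\min\Big(\frac{3s}{\gamma n},3t\alpha\Big).
\]
If $\eps_*$ is small, then $C^s\binom nsx^{(1+\gamma/2)s}\le2^{-s}$ and $x\le y:=\min(1/2,3t\alpha)$. Since $en/t\le9d/y$, we also have $\binom nty^{\gamma dt/4}\le2^{-t}$. Finally
\[
\log N\le d\log(e/\alpha)\le d(1+\log_2(9t))\log(1/y),
\]
so $y^{\gamma dt/4}\le N^{-2}$ for $t\ge L_*$, if $L_*$ is large. Now sum over $s$ and $t$.
\end{proof}

We can now fix the constants. Let $\psi(x)=x\log_2(2e/x)$. By \eqref{eq:basic}, for $0<x\le1$ and $t\ge1$,
\begin{equation}\label{eq:psi}
\sum_{a\le xdt}\binom{nt}a\le\Big(\frac e{x\alpha}\Big)^{xdt}\le N^{\psi(x)t}.
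\end{equation}
We choose, in this order:
\begin{itemize}
\item an integer $h\ge5$ with $3\psi(2/h)\le1/100$, and $0<\gamma\le1/(2h^2)$ with $2h\psi(\gamma)\le1/200$;
\item an integer $b\ge10^4$ with $2/b\le\min(\gamma/2,\eps_*(\gamma/2))$, and $\ell=12b$;
\item $\eps=\min(10^{-6},\gamma/24,\eps_*(\gamma/\ell))$, $L_1=\max(L_*(\gamma/2),L_*(\gamma/\ell))$ and $L=\ell L_1$;
\item $c_0=1/(320hL)$, $A=4000$, $\delta=\eps/(20Ab)$ and $C_0=12/\delta$.
\end{itemize}
From now on \emph{thin} means $(\gamma,L)$-thin. Any factor $e^{O(n)}$, and in particular any fixed power of $q$, is at most $p^{\theta n}$ for any fixed $\theta>0$.

\subsection{Anti-concentration}

Let $Q$ be a power of $p$. For a matrix $X$ with $m$ rows, define
\[
\mK_Q(X)=\{u\in(\Z/Q)^m:\ u^{\mathsf T}X\text{ is a constant vector}\},\qquad r(X)=\dim\mK_p(X).
\]
We call the elements of $\mK_Q(X)$ \emph{relations}. For $Q>1$, the $p$-torsion of $\mK_Q(X)$ is isomorphic to $\mK_p(X)$. Therefore
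\begin{equation}\label{eq:kernel}
|\mK_Q(X)|\le Q^{r(X)}.
\end{equation}

\begin{remark}[Witness columns]\label{rem:witness}
The differences between the first column and the others generate a $p$-group of rank at most $m$, so $m$ of them already generate it. Thus some $m+1$ columns have the same relations as $X$. To bound the probability of a relation with a given property, we may take a union bound over these columns, condition on them, and fix one of their relations with that property. Its inner product with each remaining column is then prescribed.
\end{remark}

For $0<a\le1/2$ we have
\begin{equation}\label{eq:char}
|1-a+a\ee(z)|\le\exp(-4a\|z\|^2).
\end{equation}
The next lemma follows by the method of Hal\'asz \cite{Hal}.

\begin{lemma}\label{lem:LO}
Let $x_1,\dots,x_f$ be independent Bernoulli$(a)$ variables, where $a\le1/2$. Let $u_1,\dots,u_f\in\Z/Q$ each have additive order at least $Q_1\ge p$. Then
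\[
\max_y\pr\Big(\sum_iu_ix_i=y\Big)\le\min\Big(\frac1{Q_1}+\frac C{\sqrt{fa}},\ e^{-c\min(1,fa)}\Big).
\]
\end{lemma}

\begin{proof}
By Fourier inversion, \eqref{eq:char} and H\"older's inequality, the probability is at most
\[
D^{-1}\sum_{z\bmod D}\exp(-4fa\|z/D\|^2),
\]
where $D$ is the order of one of the $u_i$. Comparison with an integral gives the first bound. The second holds because $\|z/D\|\ge1/4$ for at least a third of the residues.
\end{proof}

\begin{lemma}\label{lem:full}
Let $X$ be a $0/1$ matrix with $1\le m\le\eps n$ rows of sum $d$. Suppose that at least $c_0m/4$ rows are free and that the others are fixed. Fix $y\in(\Z/Q)^n$. The probability that $u^{\mathsf T}X-y$ is constant for some $u\in(\Z/Q)^m$ with no zero entry is at most
\[
\kappa_m:=\big(m/(dn)\big)^{200m}.
\]
\end{lemma}

\begin{proof}
Let $f$ be the number of free rows. First suppose $m\le n/d^2$. Then $u^{\mathsf T}X$ is supported on at most $md<n/2$ columns. At most one vector $y'\in y+\langle\one\rangle$ has so small a support. Expose the ones of the free rows one at a time. Call a column occupied if it lies in the support of $y'$ or already contains a one. A one placed in an unoccupied column must later be joined by another. So at least $fd/2$ ones land in occupied columns, and each does so with conditional probability at most $4md/n$. The probability is thus at most $(16md/n)^{fd/2}\le(m/(dn))^{fd/12}\le\kappa_m$.

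Now suppose $m>n/d^2$, so that $\kappa_m\ge d^{-600m}$. Adjoin $y$ as an extra row, pass to Bernoulli entries, and use Remark \ref{rem:witness}. This gives the bound $\binom n{m+2}d^m\rho^{n-m-2}\le d^{8m}\rho^{n/2}$, where $\rho$ is the bound in Lemma \ref{lem:LO} for $a=\alpha$ and $Q_1=p$. If $m\le n/\sqrt d$, then $\rho^{n/2}\le e^{-cm\sqrt d}$. Otherwise $\rho\le2/p$, and $\rho^{n/2}\le d^{-n/400}$. In both cases $\rho^{n/2}\le d^{-608m}$.
\end{proof}

\section{Unstructured null vectors}\label{sec:unstruct}

We prove Proposition \ref{prop:unstruct} from the following estimate, whose proof is in Section \ref{sec:struct}.

\begin{proposition}[Relations among few rows]\label{prop:few}
Let $X$ consist of $m\le\gamma n$ free rows.
\begin{enumerate}
\item[(a)] We have $\E[q^{r(X)};X\text{ thin}]\le e^{O(n)}$.
\item[(b)] Suppose that an event $\mE$ satisfies $\pr(\mE\mid X_Z)\le d^{-20n}$ whenever $|Z|\le\delta n/2$. Then $\E[q^{r(X)};X\text{ thin},\mE]\le e^{O(n)}d^{-n}$.
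\item[(c)] Let $1\le m\le\eps n$, and let $Q$ be a power of $p$. Let $\mE$ be the event that the rows are distinct and that $\mK_Q(X)$ contains a vector with no zero entry. Then $\binom nm\E[q^{r(X)};X\text{ thin},\mE]\le d^{-3m}$.
\end{enumerate}
\end{proposition}

\subsection{Preliminary reductions}

Cut $M$ into blocks $M_1,\dots,M_b$ of consecutive rows, with sizes $k_\beta\in\{\lfloor n/b\rfloor,\lceil n/b\rceil\}$. When we discuss one block we write $k$ for its size. Note that $2k\le\gamma n$, $\ell\eps k\le\gamma n$ and $d^k\le p^{n/50}$.

Let $\Sigma=(\sigma_1,\dots,\sigma_b)$, where $\sigma_\beta=\sigma(M_\beta)$. Given $\Sigma$, the blocks are independent, and $M_\beta$ consists of free rows conditioned on having column sums $\sigma_\beta$. Call $\Sigma$ \emph{typical} if $\pi_{k_\beta}(\sigma_\beta)\ge K^{-n}d^{-n/2}$ for every $\beta$.

Call a block \emph{admissible} if its rows are distinct, it is $(\gamma/2,L_1)$-thin, and each submatrix of at most $\eps k$ of its rows is $(\gamma/\ell,L_1)$-thin. Stacking two admissible blocks gives a thin matrix. So does stacking at most $\ell$ submatrices of admissible blocks, each with at most $\eps k$ rows.

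Let $\mathcal G$ be the event that $\Sigma$ is typical, all blocks are admissible, and all rows of $M$ are distinct. By \eqref{eq:typical} and Lemma \ref{lem:thin},
\begin{equation}\label{eq:good}
\pr(\text{$M$ has distinct rows and $\mathcal G$ fails})\le3N^{-2}.
\end{equation}

We enforce distinctness across blocks by color coding, as in \cite{AYZ}. Let $\chi$ give each of the $N$ possible rows an independent uniform color in $[b]$, independently of $M$. Put $\omega_\beta(X)=b^{k_\beta}$ if $X$ is admissible and all its rows have color $\beta$, and $\omega_\beta(X)=0$ otherwise. When $\Sigma$ is typical,
\begin{equation}\label{eq:color}
\E_\chi\prod_\beta\omega_\beta(M_\beta)=1_{\mathcal G}.
\end{equation}

For $10\le j\le J$ and $v$ modulo $p^j$, define
\[
g_{\beta,j}(v)=p^{jk}\,\E\big[\omega_\beta(M_\beta);M_\beta v\equiv0\bmod p^j\,\big|\,\Sigma,\chi\big]
=\sum_{u\in(\Z/p^j)^k}\E\big[\omega_\beta(M_\beta)\,\ee(u^{\mathsf T}M_\beta v/p^j)\,\big|\,\Sigma,\chi\big].
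\]
Put $Q=p^j/q_0$. Call $u$ \emph{low} if its reduction modulo $Q$ agrees with a constant vector outside at most $\eps k$ coordinates, and \emph{high} otherwise. Splitting the sum accordingly gives $g_{\beta,j}=g^{\lo}_{\beta,j}+g^{\hi}_{\beta,j}$. Both parts are real, by the symmetry $u\mapsto-u$. Summing over the lifts of each reduction gives
\begin{equation}\label{eq:low}
\sum_{u\text{ low}}\ee(u^{\mathsf T}Xv/p^j)=q_0^k\,1(Xv\equiv0\bmod q_0)\sum_{\bar u\bmod Q\text{ low}}\ee(\bar u^{\mathsf T}Xv/p^j).
\end{equation}

Let $\mu$ be the joint law of $\Sigma$, $\chi$ and an independent uniform $v\in(\Z/q)^n$, restricted to the event that $\Sigma$ is typical and $v$ is unstructured. It has total mass at most one. The norms $\|\cdot\|_2$ and $\|\cdot\|_\ell$ below are taken with respect to $\mu$.

\subsection{The smallest modulus}

Let $\nu(M)$ be the number of unstructured null vectors of $M$ modulo $q_0$.

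\begin{lemma}\label{lem:base}
\begin{enumerate}
\item[(a)] Let $\Sigma$ be typical, let $v$ be unstructured, and let $S$ be a set of $s\le\eps k$ rows of block $\beta$. For every $x$,
\[
q_0^k\,\pr(M_S=x,\ M_\beta v\equiv0\bmod q_0\mid\Sigma)\le p^{k/2}N^{-s}.
\]
\item[(b)] For any set $S$ of $s\le\eps n$ rows and every $x$, we have $\E[\nu(M);M_S=x]\le4q_0(Cq_0/N)^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n/(2b)\le m\le n$. Call $u\in(\Z/q_0)^m$ \emph{near} if it agrees with a constant outside at most $\eps m$ coordinates. There are at most $2^mq_0^{\eps m+1}$ near vectors. We claim that for $m$ free rows $X$, any $u$ that is not near, any unstructured $v$ and any $\sigma$,
\begin{equation}\label{eq:fourier}
\big|\E[\ee(u^{\mathsf T}Xv/q_0);\sigma(X)=\sigma]\big|\le e^{-n\sqrt d}.
\end{equation}
Indeed, pass to Bernoulli entries and express the row and column constraints by Fourier integrals. By \eqref{eq:char}, the left side is at most
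\[
d^m\sup_{z,\theta}\exp\Big(-4\alpha\sum_{i,l}\|z_i+\theta_l+u_iv_l/q_0\|^2\Big).
\]
Maximal matchings give at least $\eps m/2$ disjoint pairs with $u_i\ne u_{i'}$, and at least $\eps n/2$ disjoint pairs with $v_l\not\equiv v_{l'}\bmod p$. In each resulting $2\times2$ minor, the four angles have alternating sum $(u_i-u_{i'})(v_l-v_{l'})/q_0\notin\Z$. Their squared norms therefore sum to at least $1/(4q_0^2)$. We obtain the bound $d^m\exp(-\eps^2md/(4q_0^2))$, which proves \eqref{eq:fourier}.

For (a), expand the congruences on the other $m=k-s$ rows of the block in characters. The left side is at most
\[
q_0^sN^{-s}\pi_k(\sigma_\beta)^{-1}\big(2^mq_0^{\eps m+1}\pi_m^*+q_0^me^{-n\sqrt d}\big)\le N^{-s}q_0^{2\eps k}e^{O(n)}\le N^{-s}p^{k/2}.
\]

For (b), let $m=n-s$ and let $v$ be uniform modulo $q_0$. Then
\[
\nu(M)\le q_0^s\sum_{u\in(\Z/q_0)^m}\E_v\big[\ee(u^{\mathsf T}M_{S^c}v/q_0);v\text{ unstructured}\big].
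\]
Take the expectation of the sum on the event $M_S=x$. By \eqref{eq:fourier}, the vectors that are not near contribute at most $q_0^ne^{-n\sqrt d}N^{-s}/\pi_n^*\le N^{-s}$.

For near $u$, the average over $v$ differs from $1(u^{\mathsf T}M_{S^c}=0)$ by at most the proportion of structured vectors, which is at most $2^np^{1+\eps n-n}$. These errors sum to at most one. Write $u=t\one+w$, where $w$ has $a\le\eps m$ nonzero entries. Given $M_S=x$, the equation $u^{\mathsf T}M_{S^c}=0$ says $w^{\mathsf T}M_{S^c}=-t(d\one-\sigma(x))$. By \eqref{eq:compare} and Lemma \ref{lem:full}, these indicators contribute at most
\[
q_0(C/N)^s\Big(1+\sum_{1\le a\le\eps m}\binom na(Cq_0)^a\kappa_a\Big)\le2q_0(C/N)^s.\qedhere
\]
\end{proof}

\subsection{Low frequencies}

\begin{lemma}\label{lem:low}
For $10<j\le J$, we have $\|g^{\lo}_{\beta,j}\|_\ell\le p^{k/2}e^{O(n)}$.
\end{lemma}

\begin{proof}
Fix a typical $\Sigma$, the coloring, and an unstructured residue of $v$ modulo $q_0$. Since $\ell$ is even, we can expand the $\ell$th power using \eqref{eq:low} and conditionally independent copies $X_1,\dots,X_\ell$ of the block. Averaging over the lifts of $v$ removes every term except those with $\sum_a\bar u_a^{\mathsf T}X_a\equiv0\bmod Q$.

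Each $\bar u_a$ is a constant vector plus a vector supported on a set $S_a$ of size $\lfloor\eps k\rfloor$. There are at most $2^{\ell k}q^\ell=e^{O(n)}$ choices of the sets and constants. For each choice, \eqref{eq:kernel} bounds the number of solutions by $q^{r(Y)}$, where $Y$ is the stack of the matrices $(X_a)_{S_a}$. Also $\prod_a\omega_\beta(X_a)\le b^{\ell k}1(Y\text{ thin})$. Lemma \ref{lem:base}(a), applied to each copy, lets us remove the factors $q_0^k1(X_av\equiv0\bmod q_0)$ and make the rows of $Y$ free, at a total cost $p^{\ell k/2}$. Proposition \ref{prop:few}(a) completes the proof.
\end{proof}

For the product over the actual blocks we need a much more precise bound.

\begin{lemma}\label{lem:mainterm}
We have $\int\prod_\beta g^{\lo}_{\beta,J}\,d\mu\le Cq_0$.
\end{lemma}

\begin{proof}
Let $Q=q/q_0$. Use \eqref{eq:color} and \eqref{eq:low}, and average over the lifts of $v$ as before. The integral is at most $\E[\nu(M)W;\mathcal G]$, where $W$ counts the $\bar u\in(\Z/Q)^n$ that are low on every block and satisfy $\bar u^{\mathsf T}M=0$. Write $\bar u=t+w$, where $t$ takes a constant value $t_\beta$ on block $\beta$ and $w$ has at most $\eps k_\beta$ nonzero entries there.

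First suppose that all $t_\beta$ are equal. Then $w^{\mathsf T}M=-t_1d\one$, and $w$ determines $t$ because $p\nmid d$. On $\mathcal G$, the rows in the support of $w$ are distinct and form a thin matrix. By \eqref{eq:kernel}, Lemma \ref{lem:base}(b) and Proposition \ref{prop:few}(c), these vectors contribute at most
\[
4q_0\Big(1+\sum_{s\ge1}(Cq_0)^sd^{-3s}\Big)\le8q_0.
\]

Now fix a nonconstant $t$, say with $t_1\ne t_2$. Fix also a set $S$ containing the support of $w$, with $\lfloor\eps k_\beta\rfloor$ rows in each block, and put $s=|S|$. There are $e^{O(n)}$ such choices. If $M_S=x$, there are at most $q^{r(x)}$ solutions $w$. There are none unless $\sum_\beta t_\beta\sigma_\beta$ lies in the row span $\Gamma$ of $x$ modulo $Q$. For typical $\Sigma$, Lemma \ref{lem:base}(a) gives $\E[\nu(M);M_S=x\mid\Sigma]\le p^{n/2}N^{-s}$. So the contribution is at most
\begin{equation}\label{eq:nonconst}
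p^{n/2}\sum_{x\text{ thin}}N^{-s}q^{r(x)}\,\pr\Big(\sum_\beta t_\beta\sigma_\beta\in\Gamma\Big).
\end{equation}

The vector $\sigma_2$ is determined by the other $\sigma_\beta$. By Lemma \ref{lem:compare}, the mass of any value of $\Sigma$ is at most $e^{O(n)}\prod_{\beta\ne2}\pi_{k_\beta}(\sigma_\beta)$. Given $\sigma_3,\dots,\sigma_b$, the event in \eqref{eq:nonconst} places $(t_1-t_2)\sigma_1$ in a fixed coset of $\Gamma$. Write $t_1-t_2$ as a unit times $p^i$, where $p^i<Q$. The group $\Gamma\cap p^i(\Z/Q)^n$ has rank at most $s$, so its image under $p^iz\mapsto z\bmod p$ has at most $p^s$ elements. Hence $\sigma_1\bmod p$ has at most $p^s$ possible values. By Lemma \ref{lem:LO}, each has $\pi_k$-probability at most $d^k(2/p)^n$. The probability in \eqref{eq:nonconst} is therefore at most $p^{-0.9n}$. By Proposition \ref{prop:few}(a), all nonconstant $t$ together contribute at most $e^{O(n)}p^{-0.4n}\le1$.
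\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{lem:high}
For $10<j\le J$, we have $\|g^{\hi}_{\beta,j}\|_2\le p^{-4n}$.
\end{lemma}

\begin{proof}
Expand the square using two copies $X,X'$ of the block, and let $Y$ be their stack. Averaging over $v$ leaves only pairs of high vectors $(u,u')$ with $u^{\mathsf T}X+u'^{\mathsf T}X'=0$. There are at most $q^{r(Y)}$ of these. Let $\mathcal H$ be the event that $\sigma(X)=\sigma(X')$ and that $\mK_{p^j}(Y)$ contains some $(u,u')$ with $u$ high. By \eqref{eq:compare}, $\pr(\sigma_\beta=\sigma)\le C^k\pi_k(\sigma)$. Since $\Sigma$ is typical, we get
\begin{equation}\label{eq:high}
\|g^{\hi}_{\beta,j}\|_2^2\le e^{O(n)}d^{n/2}\,\E[q^{r(Y)};Y\text{ thin},\mathcal H],
\end{equation}
where $Y$ now consists of $2k$ free rows.

Let $\mE$ be the event that $\mK_p(Y)$ has an $A$-dimensional subspace in which every nonzero vector has at least $\delta n$ nonzero entries. Condition on at most $\delta n/2$ rows, and pass to Bernoulli entries in the others. Fix a basis of the subspace, and the $A$ constant values that it produces. By Fourier inversion and \eqref{eq:char}, each column satisfies the $A$ resulting equations with probability at most $p^{-A}+\exp(-2\delta d/p^2)\le2p^{-A}$. So the conditional probability of $\mE$ is at most
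\[
d^{2k}p^{A(2k+1)}(2p^{-A})^n\le p^{-An/2}\le d^{-20n}.
\]
By Proposition \ref{prop:few}(b), the event $\mE$ contributes at most $e^{O(n)}d^{-n/2}$ to the right side of \eqref{eq:high}.

Suppose that $\mE$ fails. Let $Z$ be the union of all supports of size less than $\delta n$ of vectors in $\mK_p(Y)$. We claim that
\begin{equation}\label{eq:localize}
r(Y)\le r(Y_Z)+A,\qquad|Z|\le3A\delta n\le\eps k/4.
\end{equation}
Take a complement in $\mK_p(Y)$ to the relations supported in $Z$. All its nonzero vectors have support of size at least $\delta n$, so its dimension is less than $A$. This gives the first inequality. If $|Z|>3A\delta n$, add the small supports one at a time. This produces unions of supports $\emptyset=Z_0\subset Z_1\subset\dots\subset Z_A$ with $2\delta n\le|Z_a\setminus Z_{a-1}|\le3\delta n$. A uniform relation supported in $Z_a$ is nonzero at each point of $Z_a$ with probability $1-1/p$. So some such relation is nonzero at $\delta n$ or more points of $Z_a\setminus Z_{a-1}$. These $A$ relations span a subspace of the kind excluded by $\mE^c$. This proves \eqref{eq:localize}.

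Now fix any set $Z$ with $|Z|\le\eps k/4$, and condition on $Y_Z$. To estimate the probability of $\mathcal H$, pass to Bernoulli entries and fix $(u,u')$ as in Remark \ref{rem:witness}. Since $u$ is high, there are at least $\eps k/4$ disjoint pairs of rows of $X$, outside $Z$, for which $u_i-u_{i'}$ has order greater than $q_0$.

Consider one column that is not a witness. Its sums in $X$ and $X'$ agree with probability $O(d^{-1/2})$. Except with probability $e^{-cd}$, at least $cd$ of the pairs contain exactly one $1$. Condition on the column up to the order within each pair; this fixes both sums. Lemma \ref{lem:LO} with $a=1/2$ then shows that the prescribed inner product occurs with probability at most $2/q_0$. So the column meets both requirements with probability $O(q_0^{-1}d^{-1/2})$, and
\[
\pr(\mathcal H\mid Y_Z)\le2^nd^{2k}\big(Cq_0^{-1}d^{-1/2}\big)^{n-2k-1}\le e^{O(n)}d^{-n/2}p^{-9n}.
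\]
Sum over $Z$, and use \eqref{eq:localize}, $q^A=e^{O(n)}$ and Proposition \ref{prop:few}(a) for $Y_Z$. We find that $\mE^c$ contributes at most $e^{O(n)}p^{-9n}$ to the right side of \eqref{eq:high}. The two contributions total at most $p^{-8n}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unstruct}}

Given $\Sigma$ and $\chi$, call $v$ \emph{flat at level $j$} if $g_{\beta,j}(v)\le p^{k_\beta}$ for all $\beta$. When $\Sigma$ is typical, every unstructured $v$ is flat at level $10$, by Lemma \ref{lem:base}(a) with $S=\emptyset$. For $j>10$, Markov's inequality with Lemmas \ref{lem:low} and \ref{lem:high} gives
\begin{equation}\label{eq:tail}
\mu(v\text{ is not flat at level }j)\le\sum_\beta\big(p^{-8n}+e^{O(n)}p^{-\ell k_\beta/2}\big)\le p^{-5n}.
\end{equation}

Let $W_*$ count the unstructured null vectors of $M$ modulo $q$ that are flat at level $J$. Let $W_j$ count the unstructured null vectors modulo $p^j$ that are flat at level $j-1$ but not at level $j$. Multiplication by a unit preserves both flatness and being unstructured. An unstructured vector has at least $q/2$ distinct unit multiples modulo $q$. Consequently, if $\Sigma$ is typical and $M$ has an unstructured integer null vector, then for every $\chi$,
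\[
\frac2qW_*+\sum_{10<j\le J}W_j\ge1.
\]
Multiply by $\prod_\beta\omega_\beta(M_\beta)$ and take expectations. By \eqref{eq:color} and the conditional independence of the blocks, the probability that $\mathcal G$ holds and that $M$ has an unstructured integer null vector is at most
\begin{equation}\label{eq:count}
\frac2q\int_{\text{flat at }J}\prod_\beta g_{\beta,J}\,d\mu+\sum_{10<j\le J}\int_{\text{flat at }j-1,\text{ not at }j}\prod_\beta g_{\beta,j}\,d\mu.
\end{equation}

Since $g_{\beta,j}\le p^{k_\beta}g_{\beta,j-1}$, each integrand in the sum is at most $p^{2n}$. By \eqref{eq:tail}, the sum is at most $np^{-3n}\le N^{-2}$.

In the first integral, replace the factors by their low parts one at a time. Each error term has one high factor. Its other factors are either bounded by $p^{k_\beta}$, by flatness, or are low parts with $L^\ell$ norm at most $p^{k_\beta}$. Since $1/2+b/\ell\le1$, H\"older's inequality bounds the total error by $bp^np^{-4n}$. Now remove the restriction to flat vectors. By H\"older's inequality and \eqref{eq:tail}, this changes the integral by at most $p^np^{-5n/2}$. What remains is at most $Cq_0$, by Lemma \ref{lem:mainterm}. Hence \eqref{eq:count} is $O(q_0/q)$, and \eqref{eq:good} completes the proof. \qed

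\section{Structured null vectors}\label{sec:struct}

It remains to prove Propositions \ref{prop:few} and \ref{prop:struct}. This section uses nothing from Section \ref{sec:unstruct}.

\subsection{Counting thin matrices of deficient rank}

Put $\eta=n^{-c_0}d^{-C_0/2}$.

\begin{lemma}\label{lem:core}
Let $1\le m\le\gamma n$. Each thin $m\times n$ matrix with row sums $d$ can be given a type $(f_0,f_1,\tau)\in\{0,\dots,n\}^3$, where $m-f_0$ is its number of distinct rows, so that the following holds. Let $X$ consist of $m$ free rows. If $\pr(\mE\mid X_Z)\le\kappa$ whenever $|Z|\le2f_0+2f_1+3\tau$, then
\[
\E\big[q^{r(X)};X\text{ thin of type }(f_0,f_1,\tau),\ \mE\big]\le\kappa^{1/20}\binom m{f_0}\Big(\frac mn\Big)^{2f_1+3\tau}\eta^{f_0+f_1+\tau}.
\]
\end{lemma}

\begin{proof}
All linear algebra in this proof is over $\F_p$. Steps 1--3 describe a fixed thin matrix, and Steps 4--6 do the counting.

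\emph{Step 1: deleting columns.} Set aside the $f_0$ rows that repeat an earlier row. Let $V$ be the span of $\one$ and the rows, so that $r(X)=m+1-\dim V$. Write $V_T$ for the vectors of $V$ supported in $T$. Choose $T$ to maximize $\dim V_T-|T|/h$, and put $t_0=\dim V_T$. Then $|T|\le ht_0\le h(m+1)<n$. Denote restriction to $T^c$ by a bar. By maximality, for $U\subset T^c$,
\begin{equation}\label{eq:packing}
\dim\bar V_U=\dim V_{T\cup U}-\dim V_T\le|U|/h.
\end{equation}
Among the distinct rows, choose $(R_i)_{i\in B}$ such that $\bar\one$ and the $\bar R_i$ form a basis of $\bar V$. There remain $r(X)-f_0+t_0$ distinct rows, which we call dependent. For each dependent row $Y$, write $\bar Y\equiv\sum_{i\in B}u_Y(i)\bar R_i$ modulo $\bar\one$.

\emph{Step 2: special rows and followers.} Choose a set $I_0$ of dependent rows and disjoint sets $I_1,I_2\subset B$, all of the same size $t$, such that both matrices $U_a=(u_Y(i))_{Y\in I_0,\,i\in I_a}$ are invertible. Take $t\ge0$ as large as possible. Call these $3t$ rows \emph{special}, and let $F$ be the span of their restrictions and $\bar\one$. Call the other dependent rows \emph{followers}, and let $f_1$ be their number. Put $\tau=t+t_0$. This defines the type, and
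\begin{equation}\label{eq:r}
r(X)=f_0+f_1+t-t_0.
\end{equation}

Let $Y$ be a follower. For $a=1,2$, subtract from $u_Y$ a combination of the $u_{Y'}$, $Y'\in I_0$, to obtain a vector that vanishes on $I_a$. If both vectors had at least two nonzero entries outside $I_1\cup I_2$, we could pick a different such entry from each and increase $t$. So one of them has at most one, and
\begin{equation}\label{eq:guide}
\bar Y\in z\bar R_i+F
\end{equation}
for some $z\in\F_p$ and $i\in B\setminus(I_1\cup I_2)$. (The term $z\bar R_i$ may be absent.) Call this term the \emph{guide} of $Y$. There are at most $mp$ possible guides.

\emph{Step 3: distinguished columns.} Let $V'$ be the span of $\bar\one$ and the $\bar R_i$ with $i\in B\setminus(I_1\cup I_2)$. Edmonds' theorem \cite{Edm} states that a matroid on $E$ has $h$ disjoint bases if $|U|\ge h(\operatorname{rk}E-\operatorname{rk}(E\setminus U))$ for all $U\subset E$. By \eqref{eq:packing}, it applies to the coordinate functionals on $V'$. So $V'$ projects injectively to each of $h$ disjoint sets of columns. Fix such a list as a function of $T$ and $V'$. One set $J_0$ in the list contains at most $3td/h$ ones of the special rows.

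Add to $T$ at most $5t+1$ columns, obtaining a set $T'$ such that $F$ projects injectively to $T'\setminus T$ and $\bar V$ projects injectively to $J_0\cup(T'\setminus T)$. Put $t'=|T'|$. If $\tau\ge1$, then $t'\le2h\tau$. If $\tau=0$, then $T=\emptyset$ and we take $T'=\{1\}$. By \eqref{eq:guide}, a follower is determined by its guide, the special rows, and its own entries in $T'$.

We claim that
\begin{equation}\label{eq:followers}
f_1\le2Ldt'.
\end{equation}
At most $Ldt'$ rows meet $T'$. A follower that misses $T'$ satisfies $\bar Y=z(\bar R_i-\phi_i)$, where $\phi_i$ is the unique element of $F$ agreeing with $\bar R_i$ on $T'\setminus T$. Proportional nonzero $0/1$ vectors are equal, so each $i$ gives at most one such follower. Moreover $R_i$ must meet $T'$, since otherwise $\phi_i=0$ and $Y=R_i$. This proves \eqref{eq:followers}.

\emph{Step 4: the data.} Fix the type. We record three things.
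\begin{itemize}
\item The repeated rows and their first occurrences. There are at most $\binom m{f_0}m^{f_0}$ choices.
\item The sets $T,T',I_0,I_1,I_2$ and, if $t\ge1$, the position of $J_0$ in its list. There are $n^{O(\tau)}$ choices.
\item The positions and guides of the followers, and their entries in $T'$.
\end{itemize}
The positions and guides can be chosen in at most $(pm^2)^{f_1}/f_1!$ ways. If $t'<L$, the entries can be chosen in at most $2^{Lf_1}$ ways. If $t'\ge L$, mark the first $1$ in $T'$ of each follower that has one. By thinness, at most $\gamma dt'$ ones remain. By \eqref{eq:psi}, there are then at most $(t'+1)^{f_1}N^{\tau/200}$ choices, and $(t'+1)^{f_1}/f_1!\le e^{t'+1}$. In all, the number of data is at most
\begin{equation}\label{eq:data}
\binom m{f_0}m^{f_0}(2^Lpm^2)^{f_1}N^{\tau/100}.
\end{equation}

\emph{Step 5: two probability bounds.} Fix the data. Let $P$ be the probability that $X$ is thin, has these data, and lies in $\mE$. Let $Z$ consist of the special rows, the followers, their guiding rows, the repeated rows and their first occurrences. Then $|Z|\le2f_0+2f_1+3\tau$. The followers and repeated rows are determined by the other rows of $Z$, so
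\begin{equation}\label{eq:first}
P\le N^{-f_0-f_1}\kappa.
\end{equation}

For the second bound, condition on the rows in $B\setminus(I_1\cup I_2)$. If $t\ge1$, this determines $J_0$. The special rows have at most
\[
3td/h+3tL+2h\gamma d\tau\le5d\tau/h
\]
ones in $J_0\cup T'$. By \eqref{eq:psi}, their entries there can be chosen in at most $N^{\tau/100}$ ways. Fix these entries. By injectivity, they determine the expansion of each row of $I_0$ in the chosen basis. On the remaining columns we thus have an equation
\[
X_{I_0}-U_1X_{I_1}-U_2X_{I_2}=D,
\]
where $D,U_1,U_2$ are known and $U_1,U_2$ are invertible.

Let $\Omega$ be the set of $0/1$ vectors on these columns with at most $d$ ones. Put $G(w)=\sum_{x\in\Omega}\ee(w\cdot x/p)$, with $w$ uniform modulo $p$. By Fourier inversion and H\"older's inequality, the equation has at most $(\E|G|^3)^t$ solutions with all rows in $\Omega$. Here we used that $U_1$ and $U_2$ permute the frequencies. Now $\E|G|^2=|\Omega|\le\Lambda$. The moment $\E|G|^4$ counts solutions of $x_1+x_2=x_3+x_4$ in $\Omega$. In each coordinate there is one allowed pattern with no ones, four with two, and one with four. Taking $y=\alpha/(1-\alpha)\le1$, we obtain
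\[
\E|G|^4\le y^{-2d}(1+4y+y^2)^n=\Lambda^2\big(1+2\alpha(1-\alpha)\big)^n\le\Lambda^{2.73}.
\]
The last step uses the standard entropy bound $\log\Lambda\ge4(\log2)\alpha(1-\alpha)n$. By Cauchy--Schwarz, $\E|G|^3\le\Lambda^{1.865}\le N^{1.87}$. Each value of the special rows has probability $N^{-3t}$, and the followers and repeated rows are again determined. Hence
\begin{equation}\label{eq:second}
P\le N^{-f_0-f_1-1.13t+\tau/100}.
\end{equation}
This bound also holds when $t=0$.

\emph{Step 6: conclusion.} Take the geometric mean of \eqref{eq:first} and \eqref{eq:second} with weights $1/20$ and $19/20$. By \eqref{eq:r}, we have $q^{r(X)}\le(N/\lambda)^{f_0+f_1}N^{t-t_0/2}$. Multiplying by \eqref{eq:data}, we bound the expectation in the lemma by
\[
\kappa^{1/20}\binom m{f_0}\Big(\frac m\lambda\Big)^{f_0}\Big(\frac{2^Lpm^2}\lambda\Big)^{f_1}N^{-\tau/20}.
\]
If $\tau\ge1$, then \eqref{eq:followers} gives $f_1\le4hLd\tau$, so $N^{-\tau/40}\le\alpha^{d\tau/40}\le\alpha^{2c_0f_1}$. If $\tau=0$ and $f_1>0$, then \eqref{eq:guide} forces $Y=\one-R_i$, so $\alpha=1/2$. In all cases $N^{-\tau/40}\le(2\alpha^{2c_0})^{f_1}$. The lemma now follows from
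\[
\frac m\lambda\le\eta,\qquad\frac{2^{L+1}pm^2\alpha^{2c_0}}\lambda\le\eta\Big(\frac mn\Big)^2,\qquad N^{-1/40}\le\frac\eta{n^3}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}

For (a), sum Lemma \ref{lem:core} over all types, with $\kappa=1$.

For (b), use $\kappa=d^{-20n}$ for the types with $2f_0+2f_1+3\tau\le\delta n/2$. For the other types use $\kappa=1$ and $\eta^{f_0+f_1+\tau}\le d^{-C_0\delta n/12}=d^{-n}$.

For (c), we have $f_0=0$. If $2f_1+3\tau\le(1-c_0/4)m$, then Lemma \ref{lem:full} lets us take $\kappa=\kappa_m$. After multiplication by $\binom nm$, these types contribute at most $2\binom nm\kappa_m^{1/20}\le2d^{-9m}$. For the other types, $f_1+\tau\ge m/4$ and
\[
\binom nm\Big(\frac mn\Big)^{2f_1+3\tau}\le e^mn^{c_0m/4}.
\]
With $\kappa=1$, they contribute at most $2e^mn^{c_0m/4}(2\eta)^{m/4}\le d^{-9m}$. This proves (c). \qed

\subsection{Proof of Proposition \ref{prop:struct}}

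Since $M$ and $M^{\mathsf T}$ have the same law, we may consider distinct rows and a left null vector $v$. Write $v\equiv a\one+w\bmod p$, where $w$ has support $S$ of size $m\le\eps n$. Then $w^{\mathsf T}M\equiv-ad\one$. Since $v$ is primitive and $p\nmid d$, we have $w\ne0$. Thus $\mK_p(M_S)$ contains a vector with no zero entry, and $q^{r(M_S)}\ge q$. By Lemma \ref{lem:thin}, all submatrices with at most $\eps n$ rows are thin, outside an event of probability at most $N^{-2}$. By \eqref{eq:compare} and Proposition \ref{prop:few}(c), the required probability is at most
\[
N^{-2}+\frac1q\sum_{m\ge1}C^md^{-3m}\le\frac2q.
\]
This proves Proposition \ref{prop:struct}, and with it Theorem \ref{thm:main}. \qed

\end{document}
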